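\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{fed}{Definition}[section]
\newtheorem{teo}[fed]{Theorem}
\newtheorem{lem}[fed]{Lemma}
\newtheorem{cor}[fed]{Corollary}
\newtheorem{pro}[fed]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[fed]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cH{\mathcal{H}}
\def\la{\lambda}
\def\mat{\mathcal{M}_n(\C)}
\def\In{\mathbb{I}_n}
\def\EOE{\hfill$\triangle$}
\def\pausa{\medskip\noindent}
\def\cop{c_{\rm op}}
\DeclareMathOperator{\Si}{Si}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf Optimal matchings of the spectra of normal matrices.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given normal matrices $A$ and $B$ of the same size, we show that their eigenvalues can be paired so that paired eigenvalues are at distance at most $1.55\,\|A-B\|$. The best dimension-free constant previously known was $2.9038\ldots$, obtained by the method of Bhatia, Davis and McIntosh. The new constant lies below $\pi/2$, which is a lower limit for that method. First we construct an operator that only connects eigenvectors of $A$ and $B$ with nearby eigenvalues, and we reduce its invertibility to a problem about systems of vectors with prescribed norms. Then we solve that problem by means of a scalar differential inequality. The argument also gives a version in terms of submajorization and a version for normal operators. We do not determine the optimal constant, which is known to exceed $1.018$.
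\end{abstract}

\noindent AMS subject classification: 15A42, 15A60, 47A55.

\noindent Keywords: normal matrices, spectral variation, optimal matching distance, majorization, vectors with prescribed norms.

\tableofcontents

\section{Introduction}

By Weyl's inequalities, the eigenvalues of two selfadjoint matrices $A$ and $B$ can be paired so that paired eigenvalues differ by at most the spectral norm $\|A-B\|$. Whether this extends to normal matrices is a classical question of perturbation theory, which goes back at least to Mirsky \cite{Mir}. The analogous statement for the Frobenius norm is the Hoffman--Wielandt theorem \cite{HW}, and the answer is also affirmative for unitary matrices \cite{BD}.

The general answer is negative. Holbrook \cite{Hol} found a counterexample of size $3$, and an example of Krause (see \cite[Ch.~VI]{Bat}) shows that a factor of at least $\sqrt{28/27}=1.018\ldots$ is needed. On the other hand, Bhatia, Davis and McIntosh \cite{BDM} proved that a factor independent of the size of the matrices is enough. This leads to the problem of finding the least such factor $\cop$ (see \cite{Bat,Bat2}).

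The proof in \cite{BDM} bounds $\cop$ by the value of an extremal problem in Fourier analysis. Bhatia, Davis and Koosis \cite{BDK} showed that this value is less than $2.91$, and H\"ormander and Bernhardsson \cite{HB} computed it to be $2.903887\ldots$ As far as we know, the dimension-free bound has not been improved since; see \cite{PR} for a recent account. Tang \cite{Tang} has recently obtained bounds that depend on the size $n$ and improve the classical one for $3\le n\le 16$.

In this paper we prove that
$$
\cop\le 1.55\ .
$$
The exact value of $\cop$ remains open, but the interval known to contain it shrinks from $[1.018\,,\,2.904]$ to $[1.018\,,\,1.55]$. The new bound cannot be reached by sharpening the inequality for spectral subspaces used in \cite{BDM}, because the constant in that inequality is at least $\pi/2$ (Remark \ref{barrera}).

Our strategy loosely resembles the treatment of optimal frame completions by Massey, Ruiz and Stojanoff \cite{MRS}. They minimize over sequences of vectors with prescribed norms, which form a non-convex set. To do so they discard the vectors, keep only data that range over a convex set, and compare these data by means of Lidskii's inequality and majorization. We show that the failure of a matching produces a system of unit vectors, indexed by the plane, with small energy and vanishing barycenter. The Gram kernels of such systems form a convex set, and majorization controls their energy. We then rule these systems out by following a few scalar quantities. The analytic estimates we need are not contained in \cite{MRS}. The use of the groups generated by $A$ and $B$ comes from \cite{BDM}, and our kernel $K$ is the one behind the estimate $\frac\pi2\Si(\pi)<2.91$ of \cite{BDK}.

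Section \ref{prelim} fixes the notation and describes the problem and the classical approach to it. In Section \ref{reduccion} we construct an operator $G(A,B)$ whose invertibility yields a matching. Section \ref{sistemas} contains the main estimate, which concerns systems of unit vectors. In Section \ref{principal} we deduce the results for matrices and for operators. The elementary properties of the kernel $K$ are proved in the Appendix.

\section{Preliminaries}\label{prelim}

\subsection{General notations.}

We write $\In=\{1,\ldots,n\}$, and $\mathbb S_n$ for the group of permutations of $\In$. The letter $\cH$ denotes a complex Hilbert space, and $L(\cH)$ its algebra of bounded operators with the operator norm. For $x,y\in\cH$ we put $[x,y]=\re\langle x,y\rangle$, which is a real inner product on $\cH$.

\pausa
Given $V\in L(\cH)$ we write $V=V_1+iV_2$ with $V_1,V_2$ selfadjoint, and we put
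$$
t\cdot V=t_1V_1+t_2V_2\quad (t\in\R^2)\ ,\qquad
\Delta(V)=V_1^2+V_2^2=\tfrac12\,(V^*V+VV^*)\ .
$$
Recall that $V$ is normal if and only if $V_1$ and $V_2$ commute. In that case $E_V$ denotes its spectral measure. We identify $\C$ with $\R^2$.

\pausa
If $X\in\mat$ is selfadjoint, $\la(X)$ is the vector of its eigenvalues in decreasing order. The vector of singular values of $V\in\mat$, also in decreasing order, is $s(V)$. Finally, $J_0$ is the Bessel function of order zero and $\Si(x)=\int_0^x\frac{\sin y}{y}\,dy$.

\subsection{Submajorization}

For $x,y\in\R^n$ we write $x\prec_w y$ if, for each $k\in\In$, the sum of the $k$ largest entries of $x$ does not exceed the corresponding sum for $y$. We use two standard facts about selfadjoint $X,Y\in\mat$ (see \cite[Ch.~III]{Bat}):
\begin{enumerate}
\item (Ky Fan) If $y_1,\ldots,y_k$ are orthonormal, then $\sum_{j=1}^k\langle Xy_j,y_j\rangle\le\sum_{j=1}^k\la_j(X)$.
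\item $\la(X+Y)\prec_w\la(X)+\la(Y)$. This is a particular case of Lidskii's inequalities.
\end{enumerate}
For $V\in\mat$ and $k\in\In$ we define
$$
\nu_k(V)=\Big(\frac1k\sum_{j=1}^k\la_j(\Delta(V))\Big)^{1/2}\ .
$$
Item 2 gives $\la(\Delta(V))\prec_w s(V)^2$. Hence
\begin{equation}\label{nu}
\nu_k(V)\le\Big(\frac1k\sum_{j=1}^k s_j(V)^2\Big)^{1/2}\le\|V\|\ .
\end{equation}

\subsection{The optimal matching problem}

\begin{fed}\rm
Let $A,B\in\mat$ be normal, with eigenvalues $a_1,\ldots,a_n$ and $b_1,\ldots,b_n$ counted with multiplicity. Their {\bf optimal matching distance} is
$$
d(A,B)=\min_{\sigma\in\mathbb S_n}\ \max_{i\in\In}\ |a_i-b_{\sigma(i)}|\ .
$$
\end{fed}

\noindent
{\bf Problem:} Find the least constant $\cop$ such that $d(A,B)\le \cop\,\|A-B\|$ for every $n$ and all normal $A,B\in\mat$. \EOE

\begin{rem}[The classical approach]\label{barrera}
Let $\delta=d(A,B)$. Hall's marriage theorem provides sets $S,T\subseteq\C$ with $\dist(S,T)\ge\delta$ such that the ranks of $E_A(S)$ and $E_B(T)$ add up to more than $n$. The two ranges then share a unit vector, so $\|E_A(S)E_B(T)\|=1$. In \cite{BDM} the proof is completed by an inequality of the form
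$$
\dist(S,T)\ \|E_A(S)E_B(T)\|\le c\,\|A-B\|\ .
$$
McEachin \cite{McE} showed that this inequality requires $c\ge\pi/2$, even for selfadjoint matrices.

The condition on the ranks says more than the existence of a common vector. It forces {\it every} matrix $G$ with $E_A(S)\,G\,E_B(T)=0$ to be singular. This stronger fact is the one we exploit. \EOE
\end{rem}

\section{Reduction to systems of vectors with prescribed norms}\label{reduccion}

Throughout the paper we use the kernel
\begin{equation}\label{laK}
K(r)=\int_0^{\pi/2}\cos\xi\,\cos(r\xi)\,d\xi=\frac{\cos(\pi r/2)}{1-r^2}\ ,\qquad r\ge0\ .
\end{equation}
It is smooth and integrable, with $K(0)=1$ and $K(3)=0$.

\begin{fed}\label{defsis}\rm
A {\bf unit system} in $\cH$ is a $C^1$ map $w:\R^2\to\cH$ with bounded derivative such that $\|w(t)\|=1$ for every $t$. We associate with it:
\begin{enumerate}
\item its {\bf energy density} $e_w(t)=\|\partial_1w(t)\|^2+\|\partial_2w(t)\|^2$;
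\item its {\bf circular means} $m(r)=\frac1{2\pi}\int_0^{2\pi}w(r\cos\varphi,r\sin\varphi)\,d\varphi$, for $r\ge0$;
\item its {\bf barycenter} $\beta(w)=m(0)+\int_0^\infty K(r)\,m'(r)\,dr\in\cH$. \EOE
\end{enumerate}
\end{fed}

\begin{rem}[Convexity]\label{convex}
An average of unit systems is not a unit system, but their Gram kernels $\langle w(t),w(t')\rangle$ can be averaged. Indeed, if $w_1,\ldots,w_k$ are unit systems in $\cH$, then $w=k^{-1/2}(w_1,\ldots,w_k)$ is a unit system in $\cH^k$ whose Gram kernel is the average of theirs. The energy density and the squared norm of the barycenter are linear in the Gram kernel:
$$
e_w=\frac1k\sum_{j=1}^k e_{w_j}\qquad\text{and}\qquad \|\beta(w)\|^2=\frac1k\sum_{j=1}^k\|\beta(w_j)\|^2\ .
$$
This is what allows us to apply majorization in Section \ref{principal}. \EOE
\end{rem}

\noindent
Let $A,B\in L(\cH)$ be normal and let $V=A-B$. Consider the unitary operators $W(t)=e^{-i\,t\cdot A}\,e^{i\,t\cdot B}$, for $t\in\R^2$, and their circular means
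$$
M(r)=\frac1{2\pi}\int_0^{2\pi}W(r\cos\varphi,r\sin\varphi)\,d\varphi\ .
$$
Since $A_1A_2=A_2A_1$ and $B_1B_2=B_2B_1$, we have
\begin{equation}\label{derivada}
\partial_jW(t)=-i\,e^{-i\,t\cdot A}\,V_j\,e^{i\,t\cdot B}\ ,\qquad j=1,2\ .
\end{equation}
In particular $\|M'(r)\|\le\|V\|$. Hence we can define, by a norm convergent integral,
\begin{equation}\label{elG}
G=G(A,B)=I+\int_0^\infty K(r)\,M'(r)\,dr\ .
\end{equation}

\begin{pro}\label{propG}
With the previous notations:
\begin{enumerate}
\item If $\|z\|=1$, then $w_z(t)=W(t)z$ is a unit system such that
$$
\beta(w_z)=Gz\qquad\text{and}\qquad e_{w_z}(t)=\big\langle\Delta(V)\,e^{i\,t\cdot B}z\,,\,e^{i\,t\cdot B}z\big\rangle\ .
$$
\item If $Ax=ax$, $By=by$ and $|a-b|>\pi/2$, then $\langle Gy,x\rangle=0$.
\end{enumerate}
\end{pro}

\begin{proof}
Item 1 follows from Eqs. \eqref{derivada} and \eqref{elG}. For item 2, note that $\langle W(t)y,x\rangle=e^{i\,t\cdot(b-a)}\langle y,x\rangle$. Hence $\langle M(r)y,x\rangle=J_0(\rho r)\,\langle y,x\rangle$ with $\rho=|a-b|$, and
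$$
\langle Gy,x\rangle=\Big(1+\int_0^\infty K(r)\,\frac{d}{dr}J_0(\rho r)\,dr\Big)\,\langle y,x\rangle\ .
$$
By Lemma \ref{simbolo}, the factor in parentheses vanishes when $\rho>\pi/2$.
\end{proof}

\begin{cor}\label{rango}
Let $A,B\in\mat$ be normal and let $k\in\In$. If $\dim\ker G(A,B)<k$, then there is $\sigma\in\mathbb S_n$ such that $|a_i-b_{\sigma(i)}|\le\pi/2$ for at least $n-k+1$ indices $i$.
\end{cor}

\begin{proof}
Take orthonormal bases $\{x_i\}$ and $\{y_j\}$ with $Ax_i=a_ix_i$ and $By_j=b_jy_j$. The matrix $(\langle Gy_j,x_i\rangle)_{i,j}$ has rank at least $n-k+1$, so it has a non-zero minor of that order. Some term in the expansion of this minor is non-zero. This gives $n-k+1$ non-zero entries lying in different rows and different columns. By Proposition \ref{propG}, each of their positions $(i,j)$ satisfies $|a_i-b_j|\le\pi/2$. Extend this partial pairing to a permutation.
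\end{proof}

\section{Barycenters of unit systems with small energy}\label{sistemas}

Consider the following functions on $(0,3]$:
\begin{equation}\label{pesos}
\omega(r)=\begin{cases} r/2& \text{if } r\le5/3\\ (5+r)/8&\text{if } r>5/3\end{cases}
\qquad\text{and}\qquad
p(r)=\begin{cases} 2r& \text{if } r\le5/3\\ 2r^2&\text{if } r>5/3\ .\end{cases}
\end{equation}
We also put $\kappa=-K'$ and
\begin{equation}\label{theta}
\theta=\int_0^3K(r)\,\omega(r)\,dr+\int_3^\infty|K(r)|\,dr\ .
\end{equation}
In the Appendix we show that $\kappa>0$ and $1-K\le p\,\kappa$ on $(0,3]$, and that $\theta<0.97$. This section is devoted to the following result.

\begin{teo}\label{baricentro}
Let $v\ge1$ and let $w$ be a unit system such that $e_w\le v^2$ on $\R^2$. Then
$$
\|\beta(w)\|\ge1-\theta\,v^2\ .
$$
\end{teo}

\subsection{The speed of the circular means}

If the mean $m(r)$ is short, then $w$ must oscillate along the circle of radius $r$. This leaves less energy for radial motion. The next lemma makes this precise. Its use of the orthogonality between $w$ and its derivatives is familiar from the Mandelstam--Tamm inequality \cite{MT}.

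\begin{lem}\label{velocidad}
Let $w$ be as in Theorem \ref{baricentro}. Fix $r\in(0,3]$ and a unit vector $u\in\cH$, and put $h=[m(r),u]$. Then
$$
\big|\,[m'(r),u]\,\big|\le v^2\,\omega(r)+\frac{\|m(r)\|^2-h^2}{p(r)}\ .
$$
\end{lem}

\begin{proof}
We use polar coordinates. Write $\mathbb E$ for the average over $\varphi$ on the circle of radius $r$, and $m=m(r)$. Wirtinger's inequality gives
$$
\mathbb E\,\|\partial_\varphi w\|^2\ge\mathbb E\,\|w-m\|^2=1-\|m\|^2\ .
$$
Since $e_w=\|\partial_rw\|^2+r^{-2}\|\partial_\varphi w\|^2$, we obtain
\begin{equation}\label{radial}
\mathbb E\,\|\partial_rw\|^2\le v^2-\frac{1-\|m\|^2}{r^2}\ .
\end{equation}
The norm of $w$ is constant, so $[\partial_rw,w]=0$. Therefore
$$
[m'(r),u]=\mathbb E\,[\partial_rw\,,\,u-hw]\ ,\qquad\text{where}\qquad\mathbb E\,\|u-hw\|^2=1-h^2\ .
$$
By Eq. \eqref{radial}, for every $\gamma>0$ we have
\begin{align*}
\big|\,[m'(r),u]\,\big|&\le\frac1{2\gamma}\,\mathbb E\,\|\partial_rw\|^2+\frac\gamma2\,(1-h^2)\\
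&\le\frac{v^2}{2\gamma}+(1-h^2)\Big(\frac\gamma2-\frac1{2\gamma r^2}\Big)+\frac{\|m\|^2-h^2}{2\gamma r^2}\ .
\end{align*}
If $r\le5/3$ we take $\gamma=1/r$. The middle term vanishes, and we get the statement.

\pausa
If $r>5/3$ we take $\gamma=1$. The last term is again the required one. Since $v\ge1$, the first two terms add up to at most
$$
\frac{v^2}2+\frac12\Big(1-\frac1{r^2}\Big)\le v^2\Big(1-\frac1{2r^2}\Big)\le v^2\ \frac{5+r}8\ .
$$
The last inequality is equivalent to $(r-2)^2(r+1)\ge0$.
\end{proof}

\subsection{Proof of Theorem \ref{baricentro}}

The last term in Lemma \ref{velocidad} measures the component of $m(r)$ orthogonal to $u$. We cancel it by letting $u$ follow the direction of the partial barycenters.

\pausa
We may assume that $\theta v^2<1$. For $r\in[0,3]$ define
$$
Y(r)=\int_0^r\kappa(x)\,m(x)\,dx\ ,\qquad g(r)=1-v^2\int_0^r\omega(x)\,dx\ ,\qquad\Gamma(r)=\int_0^r\kappa(x)\,g(x)\,dx\ .
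$$
Since $K(0)=1$ and $K(3)=0$, integration by parts gives
\begin{equation}\label{partes}
Y(3)=m(0)+\int_0^3K\,m'\qquad\text{and}\qquad\Gamma(3)=1-v^2\int_0^3K\,\omega>0\ .
\end{equation}
Moreover, $\Gamma>0$ on $(0,3]$. Indeed, $g$ is decreasing and $\kappa>0$. Thus $\Gamma(r)>0$ if $g(r)\ge0$, while $\Gamma(r)\ge\Gamma(3)$ if $g(r)<0$.

\pausa
As $r\to0^+$, the vector $Y(r)/(1-K(r))$ tends to the unit vector $m(0)$. Hence there is a largest $r_*\in(0,3]$ such that $Y$ does not vanish on $(0,r_*)$. On this interval put
$$
u=\frac{Y}{\|Y\|}\qquad\text{and}\qquad h=[m,u]\ .
$$
These functions are $C^1$, and $h(0^+)=1$. From $Y'=\kappa\, m$ we get
\begin{equation}\label{movil}
\|Y\|'=\kappa\,h\qquad\text{and}\qquad u'=\frac{\kappa}{\|Y\|}\,(m-h\,u)\ .
\end{equation}
Since $\|m\|\le1$, Lemma \ref{kappa} shows that $\|Y\|\le1-K\le p\,\kappa$. Also $\|m\|^2-h^2\ge0$. Using Eq. \eqref{movil} and Lemma \ref{velocidad} we obtain
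$$
h'=[m',u]+\frac{\kappa}{\|Y\|}\,(\|m\|^2-h^2)\ \ge\ -v^2\omega+\Big(\frac{\kappa}{\|Y\|}-\frac1p\Big)(\|m\|^2-h^2)\ \ge\ -v^2\omega\ .
$$
Therefore $h\ge g$ on $(0,r_*)$. The first identity in Eq. \eqref{movil} then gives $\|Y\|\ge\Gamma$ on this interval. By continuity, $\|Y(r_*)\|\ge\Gamma(r_*)>0$. This forces $r_*=3$, and so $\|Y(3)\|\ge\Gamma(3)$.

\pausa
Finally, $\|m'(r)\|\le v\le v^2$ for every $r$. By Eq. \eqref{partes},
$$
\|\beta(w)\|\ge\|Y(3)\|-v^2\int_3^\infty|K|\ \ge\ 1-v^2\int_0^3K\,\omega-v^2\int_3^\infty|K|=1-\theta\,v^2\ .
$$
This completes the proof. \qed

\section{On the spectral variation of normal matrices and operators}\label{principal}

From now on we fix $v_0=\pi/3.1$. Then $1<v_0^2<1.03$, so that
\begin{equation}\label{v0}
1.55\,v_0=\frac\pi2\qquad\text{and}\qquad\theta\,v_0^2<0.97\cdot1.03<1\ .
\end{equation}

\subsection{Matrices}

\begin{teo}\label{main}
Let $A,B\in\mat$ be normal, with eigenvalues $a_1,\ldots,a_n$ and $b_1,\ldots,b_n$. Then
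\begin{enumerate}
\item $d(A,B)\le1.55\ \nu_1(A-B)\le1.55\,\|A-B\|$. In particular, $\cop\le1.55$.
\item More generally, for each $k\in\In$ there is $\sigma\in\mathbb S_n$ such that
$$
|a_i-b_{\sigma(i)}|\le1.55\ \nu_k(A-B)
$$
for all but at most $k-1$ indices $i$.
\end{enumerate}
\end{teo}

\begin{proof}
By Eq. \eqref{nu}, item 1 is the case $k=1$ of item 2. Let $V=A-B$. If $\nu_k(V)=0$ then $A=B$ and there is nothing to prove. Otherwise, after multiplying $A$ and $B$ by the same positive number, we may assume that $\nu_k(V)=v_0$. By Eq. \eqref{v0} and Corollary \ref{rango}, it is enough to show that $\dim\ker G(A,B)<k$.

\pausa
Suppose that $z_1,\ldots,z_k$ are orthonormal vectors in $\ker G(A,B)$. Consider the unit system
$$
w=k^{-1/2}(w_{z_1},\ldots,w_{z_k})\ .
$$
By Proposition \ref{propG} and Remark \ref{convex}, $\beta(w)=0$. For each $t$ the vectors $y_j=e^{i\,t\cdot B}z_j$ are orthonormal, so Ky Fan's inequality gives
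$$
e_w(t)=\frac1k\sum_{j=1}^k\langle\Delta(V)\,y_j,y_j\rangle\le\nu_k(V)^2=v_0^2\ .
$$
Theorem \ref{baricentro} now yields $\|\beta(w)\|\ge1-\theta v_0^2>0$, which is a contradiction.
\end{proof}

\begin{rem}
By the case of equality in Weyl's inequalities (see \cite[Lemma 6.1]{MRS}), $\nu_1(V)=\|V\|$ holds only when $V^*V$ and $VV^*$ have a common eigenvector for their largest eigenvalue. In every other case the first bound in item 1 is strictly smaller than the second. For instance, if $V^2=0$ then $\nu_1(V)=\|V\|/\sqrt2$. \EOE
\end{rem}

\subsection{Operators}

Lower bounds for the distance between unitary orbits of normal operators rest on a comparison of their spectral projections (see \cite{Dav,HN}). Our argument gives such a comparison with the same constant. For a non-empty set $T\subseteq\C$ we write $T_\delta=\{z\in\C:\dist(z,T)\le\delta\}$.

\begin{teo}\label{operadores}
Let $A,B\in L(\cH)$ be normal and let $\delta=1.55\,\|A-B\|$. Then
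\begin{enumerate}
\item The unital $C^*$-algebra generated by $A$ and $B$ contains an invertible operator $G$ such that $E_A(S)\,G\,E_B(T)=0$ for all Borel sets $S,T$ with $\dist(S,T)>\delta$.
\item For every non-empty Borel set $T$, the projection $E_B(T)$ is equivalent to a subprojection of $E_A(T_\delta)$ in the von Neumann algebra generated by $A$ and $B$.
\end{enumerate}
\end{teo}

\begin{proof}
If $A=B$ take $G=I$. Otherwise we normalize so that $\|A-B\|=v_0$, that is, $\delta=\pi/2$. Let $G=G(A,B)$, which belongs to the $C^*$-algebra in the statement.

\pausa
1. Since $\|\Delta(A-B)\|\le v_0^2$, Proposition \ref{propG} and Theorem \ref{baricentro} give $\|Gz\|\ge(1-\theta v_0^2)\|z\|$ for every $z\in\cH$. The same bound holds for $G^*=G(B,A)$. Hence $G$ is invertible.

Given $\varepsilon>0$, split the spectrum of $A$ into finitely many Borel sets of diameter less than $\varepsilon$, each of them contained in $S$ or disjoint from $S$. Choose a point in each set, and let $A_\varepsilon$ be the corresponding step function of $A$. Define $B_\varepsilon$ in the same way, using $T$. By item 2 of Proposition \ref{propG},
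$$
E_A(S)\,G(A_\varepsilon,B_\varepsilon)\,E_B(T)=0\ .
$$
By Eq. \eqref{derivada} and dominated convergence, $G(A_\varepsilon,B_\varepsilon)\to G$ in norm as $\varepsilon\to0$. This proves item 1.

\pausa
2. Apply item 1 to the sets $S_j=\{z:\dist(z,T)\ge\delta+1/j\}$, which increase to $\C\setminus T_\delta$. It follows that $G$ maps the range of $E_B(T)$ injectively into the range of $E_A(T_\delta)$. The partial isometry in the polar decomposition of $G\,E_B(T)$ gives the equivalence.
\end{proof}

\begin{rem}
Together with Krause's example, Theorem \ref{main} shows that
$$
1.018<\cop\le1.55\ .
$$
We do not claim that the upper bound is sharp. We have not optimized the kernel $K$, and the only information about $A-B$ that enters the proof is the operator $\Delta(A-B)$. \EOE
\end{rem}

\section{Appendix: The kernel $K$}

Recall the definitions of $K$, $\omega$, $p$ and $\theta$ in Eqs. \eqref{laK}, \eqref{pesos} and \eqref{theta}, and that $\kappa=-K'$.

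\subsection{The support of the symbol}

\begin{lem}\label{simbolo}
If $\rho>\pi/2$, then $\displaystyle 1+\int_0^\infty K(r)\,\frac d{dr}J_0(\rho r)\,dr=0$.
\end{lem}

\begin{proof}
For $\re q>0$, the Laplace transform of $r\mapsto J_0(\rho r)$ at $q$ is $(q^2+\rho^2)^{-1/2}$. Integrating by parts,
$$
1+\int_0^\infty e^{-qr}\,\frac d{dr}J_0(\rho r)\,dr=\frac q{\sqrt{q^2+\rho^2}}\ .
$$
Put $q=\varepsilon+i\xi$ with $\varepsilon>0$ and take real parts. Then multiply by $\cos\xi$ and integrate over $\xi\in[0,\pi/2]$. By Fubini's theorem and Eq. \eqref{laK},
$$
1+\int_0^\infty e^{-\varepsilon r}K(r)\,\frac d{dr}J_0(\rho r)\,dr=\int_0^{\pi/2}\cos\xi\ \re\frac{\varepsilon+i\xi}{\sqrt{(\varepsilon+i\xi)^2+\rho^2}}\ d\xi\ .
$$
Let $\varepsilon\to0$. Since $K$ is integrable and $J_0'$ is bounded, the left side tends to the quantity in the statement. Since $\rho>\pi/2$, the fraction on the right converges uniformly to the purely imaginary function $i\xi/\sqrt{\rho^2-\xi^2}$. Hence the right side tends to $0$.
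\end{proof}

\subsection{Two estimates}

\begin{lem}\label{kappa}
For $r\in(0,3]$ we have $\kappa(r)>0$ and $1-K(r)\le p(r)\,\kappa(r)$.
\end{lem}

\begin{proof}
By Eq. \eqref{laK},
$$
\kappa(r)=\int_0^{\pi/2}\xi\cos\xi\,\sin(r\xi)\,d\xi\ .
$$
Thus $\kappa$ is positive and concave on $(0,2]$, and it is increasing on $[0,1]$. Note also that $p(r)\ge2r$ on $(0,3]$.

\pausa
If $0<r\le1$, then $1-K(r)=\int_0^r\kappa\le r\,\kappa(r)$.

\pausa
If $1\le r\le2$, we use the values $\kappa(1)=\pi/8$, $\kappa(2)=4/9$ and $K(2)=1/3$. By concavity $\kappa(r)\ge\pi/8$, and so
$$
1-K(r)\le\frac23<\frac\pi4\le2r\,\kappa(r)\ .
$$
If $2\le r\le3$, then $\sin\frac{\pi r}2\le0$ and $\cos\frac{\pi r}2\le0$. Hence $K(r)\ge0$, and differentiating the closed form of $K$ gives
$$
2r^2\kappa(r)=\frac{\pi r^2}{r^2-1}\,\Big|\sin\frac{\pi r}2\Big|+\frac{4r^3}{(r^2-1)^2}\,\Big|\cos\frac{\pi r}2\Big|\ \ge\ \pi\,\Big|\sin\frac{\pi r}2\Big|+\frac{27}{16}\,\Big|\cos\frac{\pi r}2\Big|\ \ge\ 1\ .
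$$
This proves both claims on the last interval.
\end{proof}

\begin{lem}\label{cuenta}
We have
$$
\theta=\tfrac12\Si\big(\tfrac\pi2\big)+\tfrac78\Si(\pi)-\tfrac18\Si\big(\tfrac\pi3\big)-\tfrac12\Si\big(\tfrac{4\pi}3\big)-\tfrac14\Si(2\pi)\ <\ 0.97\ .
$$
\end{lem}

\begin{proof}
Let $\phi_\pm(r)=\dfrac{\sin\big(\pi(r\pm1)/2\big)}{r\pm1}$. Partial fractions give
$$
K(r)=\tfrac12\big(\phi_-(r)+\phi_+(r)\big)\qquad\text{and}\qquad r\,K(r)=\tfrac12\big(\phi_-(r)-\phi_+(r)\big)\ .
$$
Therefore
\begin{align*}
F_0(x)&:=\int_0^xK(r)\,dr=\tfrac12\Si\big(\tfrac{\pi(x-1)}2\big)+\tfrac12\Si\big(\tfrac{\pi(x+1)}2\big)\ ,\\
F_1(x)&:=\int_0^xr\,K(r)\,dr=\Si\big(\tfrac\pi2\big)+\tfrac12\Si\big(\tfrac{\pi(x-1)}2\big)-\tfrac12\Si\big(\tfrac{\pi(x+1)}2\big)\ .
\end{align*}
For each integer $j\ge1$ the function $K$ has constant sign on $[2j+1,2j+3]$. The integral of $|K|$ over this interval is thus $\frac12\,|\Si((j+2)\pi)-\Si(j\pi)|$. The numbers $\Si(j\pi)$ decrease to $\pi/2$ along odd $j$ and increase to $\pi/2$ along even $j$. Summing over $j$ we get
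$$
\int_3^\infty|K|=\tfrac12\big(\Si(\pi)-\Si(2\pi)\big)\ .
$$
On the other hand, by Eq. \eqref{pesos},
$$
\int_0^3K\,\omega=\tfrac12F_1\big(\tfrac53\big)+\tfrac58\Big(F_0(3)-F_0\big(\tfrac53\big)\Big)+\tfrac18\Big(F_1(3)-F_1\big(\tfrac53\big)\Big)\ .
$$
Adding the last two identities gives the formula for $\theta$. The power series of $\Si$ yields the following values, each with an error smaller than $10^{-5}$:
$$
\begin{array}{c|ccccc}
x&\pi/3&\pi/2&\pi&4\pi/3&2\pi\\\hline
\Si(x)&0.98546&1.37076&1.85194&1.72069&1.41815
\end{array}
$$
Hence $0.9677<\theta<0.9678$.
\end{proof}

\end{document}
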